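\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\p}{\partial}
\newcommand{\veps}{\varepsilon}
\newcommand{\con}{\mathrm{con}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Res}{Res}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Legendre flows of the KdV hierarchy and the conifold gap of the quintic threefold}
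\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conifold gap conjecture of Huang, Klemm and Quackenbush for the Gromov--Witten theory of the quintic threefold in all genera, including the value of the leading coefficient. We show that, inside the Gromov--Witten theory of a Fano fivefold, the conifold singularity of the quintic cancels against the singularity of a single KdV tau function. We compute the latter along a Legendre flow of the KdV hierarchy.
\end{abstract}

\tableofcontents

\section{Introduction}

The higher genus theory of a semisimple Frobenius manifold \cite{Du} is well understood. Its free energies solve the loop equation of Dubrovin and Zhang \cite{DZ}, and by the work of Givental and Teleman \cite{G01,Tel} they are built from copies of the Witten--Kontsevich tau function of the KdV hierarchy \cite{Kon,Wit}. The loop equation was extended to Frobenius manifolds with non-flat unity in \cite{GFM2,GFM1}. In \cite{LQZ}, Liu, Qu and Zhang enlarged the associated hierarchies by the flows of Legendre fields and proved that the free energies are invariant under Legendre transformations. Their first example is the KdV hierarchy with the Legendre field $v^{-1/2}\p_v$, a finite shift along which is a B\"acklund transformation.

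These results on the free energies require semisimplicity. The Frobenius manifolds of Calabi--Yau threefolds are nowhere semisimple, and determining their free energies is one of the oldest problems of the subject. For the quintic threefold, Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV} and Yamaguchi and Yau \cite{YY} predicted that the genus $g$ free energy is determined by the lower ones up to $3g-2$ constants. Huang, Klemm and Quackenbush \cite{HKQ} proposed boundary conditions which fix these constants up to genus $51$. Most of this programme has been proved. Genus one is due to Zinger \cite{Zin}. The polynomial structure and the holomorphic anomaly equations were established by Chang, Guo and Li \cite{CGL1,CGL2} and by Guo, Janda and Ruan \cite{GJR}, who also treated the orbifold point. The Castelnuovo bound was proved by Liu and Ruan \cite{LR}.

The remaining boundary condition, which supplies $2g-2$ of the constants, is the \emph{conifold gap}. It asserts that, in the frame and the flat coordinate $t_c$ adapted to the conifold point, the genus $g$ free energy has the form
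\[
\frac{(-1)^{g-1}B_{2g}}{2g(2g-2)}\,t_c^{2-2g}+O(1),\qquad g\ge2,
\]
where $B_{2g}$ are the Bernoulli numbers. The leading term was predicted by Ghoshal and Vafa \cite{GV}, and the absence of all other poles in \cite{HKQ}. Brini \cite{Bri} proved the analogous statement for local $\bbP^2$, whose equivariant theory is semisimple. To our knowledge, for the quintic it has been verified only in low genus.

In the present paper we prove the conifold gap for the quintic in all genera (Theorem \ref{main}). We realize the quintic as a fixed component of a $\C^*$-action on a Fano fivefold $Z$. The invariants of $Z$ are polynomial in the Novikov variables, so they have no singularity at the conifold point. On the other hand, they are built from the theory of the quintic and six KdV tau functions. We construct a polarization which is holomorphic at the conifold point and in which these seven theories do not interact. The gap follows because one tangent direction of the quintic is holomorphic there and has no component in the KdV theories. The leading coefficient follows because exactly one KdV theory becomes singular, and to leading order it is evaluated along the Legendre flow of \cite{LQZ}.

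Several ingredients come from earlier work. Relating the quintic to point theories by localization on a larger space with polynomial invariants is the idea of the mixed-spin-P fields of Chang, Li, Li and Liu \cite{CLLL} and of \cite{CGL1}; a blow-up was used for localization by Fan and Lee \cite{FL}. The calculus of polarizations is due to Givental \cite{G01}, Aganagic, Bouchard and Klemm \cite{ABK} and Coates and Iritani \cite{CI}. Regularity where eigenvalues collide was studied by Milanov \cite{Mil} in singularity theory. The numbers computed in Section \ref{sec:kdv} are known in other forms \cite{IKT,KN}.

The paper is organized as follows. In Sect.\,2 we define the conifold frame and state the theorem. In Sect.\,3 we evaluate the KdV free energies along a Legendre flow. In Sect.\,4 we study changes of polarization. In Sect.\,5 we split the theory of $Z$, and in Sect.\,6 we prove the theorem. Sect.\,7 treats genus two, and Sect.\,8 contains concluding remarks.

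\section{The conifold frame}

\subsection{Periods and free energies}

Let $Y\subset\bbP^4$ be a smooth quintic, with hyperplane class $H$ and Euler characteristic $\chi=-200$. Let $F_g(t)$ be its genus $g$ Gromov--Witten potential at the point $tH$, including the degree zero terms. On $P=\C[h]/(h^4)$ we use the symplectic form
\[
\pair ab=5\operatorname{Coef}_{h^3}\big(a(-h)b(h)\big).
\]
The periods of the mirror quintic are the components of
\[
\Pi(y)=\sum_{d\ge0}y^{d+h}\frac{\prod_{m=1}^{5d}(5h+m)}{\prod_{m=1}^d(h+m)^5}\in P.
\]
Put $D=y\p_y$ and $\delta=1-5^5y$. The Picard--Fuchs equation gives \cite{CdGP}
\begin{equation}\label{yukawa}
\pair\Pi{D\Pi}=\pair\Pi{D^2\Pi}=0,\qquad \pair\Pi{D^3\Pi}=5/\delta .
\end{equation}
The points $X=c\,\Pi(y)$ with $c\in\C^*$ form a Lagrangian cone $\Lambda\subset P$. We use the coefficients $x^0,x^1$ of $1,h$ as coordinates on $\Lambda$, and define
\begin{equation}\label{calF}
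\cF_g=(x^0)^{2-2g}F_g(x^1/x^0)\quad(g\ne1),\qquad
\cF_1=F_1(x^1/x^0)-\Big(\frac{\chi}{24}-1\Big)\log x^0 .
\end{equation}
By the mirror theorem \cite{G98,LLY}, $\Lambda$ consists of the points $x^0+x^1h+\frac15\p_1\cF_0\,h^2-\frac15\p_0\cF_0\,h^3$.

Fix a path in $\C\setminus\{0,5^{-5}\}$ from $y=0$ to the conifold point $\delta=0$, for instance the real segment. We allow it to be perturbed so as to avoid a discrete set of points. The functions $\cF_g$ converge and can be continued along it; this is known from \cite{CGL1} and also follows from Proposition \ref{prop:split}. We write $\cO$ for the ring of holomorphic germs at $\delta=0$, and $\cM\supset\cO$ for the field of meromorphic germs on a small sector containing the end of the path. Objects with coefficients in $\cO$ are called \emph{regular}.

At $\delta=0$ the exponents are $0,1,1,2$ and the monodromy is a symplectic transvection \cite{CdGP}. Thus there are a vector $a_1\in P$ and a constant $k\neq0$ such that
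\begin{equation}\label{coni}
\Pi-k\pair{a_1}{\Pi}\log\delta\cdot a_1\ \text{ is regular},\qquad
\pair{a_1}{\Pi}=\sqrt5\,\delta+O(\delta^2).
\end{equation}
In particular $\pair a\Pi$ is regular for all $a\in a_1^\perp$. Choose any $a_0\in a_1^\perp$ such that $\pair{a_0}\Pi$ does not vanish at $\delta=0$, and put
\[
X^0=\pair{a_0}X,\qquad X^1=\pair{a_1}X,\qquad t_c=X^1/X^0 .
\]
Then $t_c$ is a local coordinate at the conifold point.

\subsection{The gap theorem}

Let $T=T_X\Lambda$, let $A_\infty$ be the span of $h^2,h^3$, and let $A$ be the span of $a_0,a_1$. Identify $A_\infty$ with $T^*$ by $\ell\mapsto\pair\ell\cdot$. Since $A$ is Lagrangian and transversal to $T$, it is the graph $\{\ell+\Delta_A\ell\mid\ell\in A_\infty\}$ of a symmetric bivector $\Delta_A\in\operatorname{Sym}^2T$.

\begin{defn}[\cite{ABK,BCOV}]\label{def:con}
For $g\ge2$, the free energy $\cF_g^\con$ in the conifold frame is the sum over stable graphs of genus $g$ without legs, weighted by the inverse of the number of automorphisms. An edge carries $\Delta_A$, and an $n$-valent vertex of genus $g'$ carries the $n$-th derivative of $\cF_{g'}$ in the coordinates $x^0,x^1$.
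\end{defn}

By the Feynman rule proved in \cite{CGL2}, this is the function obtained in \cite{HKQ} by evaluating the Yamaguchi--Yau polynomial on the conifold periods. It is homogeneous of degree $2-2g$ on $\Lambda$.

\begin{lem}\label{lem:leg}
The differential $d\cF_g^\con$ is the same sum taken over stable graphs with one leg.
\end{lem}

\begin{proof}
Write a vector of $A$ as $(x_a,p_a)$ in the Darboux coordinates given by the mirror theorem. Then $\Delta_A(p_a-\cF_0''x_a)=x_a$. Differentiating, we get $\p\Delta_A=\Delta_A(\p\cF_0'')\Delta_A$. So the derivative of a vertex attaches a leg to it, and the derivative of an edge inserts a trivalent vertex of genus zero carrying the leg. Every stable graph with one leg arises in exactly one of these ways.
\end{proof}

\begin{thm}\label{main}
For every $g\ge2$ the function
\[
\cF_g^\con-\frac{(-1)^{g-1}B_{2g}}{2g(2g-2)}\,(X^1)^{2-2g}
\]
extends holomorphically to the conifold point.
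\end{thm}

\section{A Legendre flow of the KdV hierarchy}\label{sec:kdv}

Let $\tau=\exp\sum_g\veps^{2g-2}\cW_g$ be the Witten--Kontsevich tau function, written in the variables $r_k=t_k-\delta_{k1}$. For $g\ge2$, the restriction of $\cW_g$ to $r_0=0$ is $r_1^{2-2g}$ times a polynomial in the ratios $r_k/r_1$. This polynomial is homogeneous of weight $3g-3$ when $r_k/r_1$ has weight $k-1$.

\begin{prop}\label{prop:kdv}
Let $g\ge2$. At the point $r_0=0$, $r_k=\alpha\beta^{k-1}(2k-1)!!$ $(k\ge1)$ we have
\[
\cW_g=-\frac{B_{2g}}{2g(2g-2)}\big(\alpha^2\beta^{-3}\big)^{1-g}.
\]
\end{prop}

\begin{proof}
By homogeneity the value is $c_g(\alpha^2\beta^{-3})^{1-g}$ for some constant $c_g$. Restrict $\tau$ to
\[
r_0=x+N,\qquad r_k=(2k-1)!!\,N\quad(k\ge1),
\]
as a formal series in $x+N$. The dispersionless limit of the flow $\p_N$ is $v_N=(1-2v)^{-1/2}v_x$. Up to an affine change of $v$, this is the Legendre flow of \cite[Sect.\,5]{LQZ}.

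The function $v=\p_x^2\cW_0$ solves $\sum_k r_kv^k/k!=0$, so $(1-2v)^{-1/2}=-x/N$. The genus zero two-point functions are $\p_x\p_N\cW_0=1+N/x$ and $\p_N^2\cW_0=\log(-x/N)$. By the string equation, $\cW_g$ for $g\ge1$ is unchanged when $r_0$ is replaced by $0$ and $r_k$ by
\[
\sum_{j}r_{k+j}\frac{v^j}{j!}=(2k-1)!!\,N(1-2v)^{-k-1/2}.
\]
Hence, up to an additive constant in genus one,
\begin{gather*}
\cW_0=\frac{x^2}4+xN+\frac{N^2}2\log\Big(-\frac xN\Big)+\frac34N^2,\\
\cW_1=\frac1{12}\log N-\frac18\log(-x),\qquad \cW_g=c_gN^{2-2g}\quad(g\ge2).
\end{gather*}

For a KdV tau function, the Wronskian of the two Baker functions is constant \cite{AvM}:
\[
\tau_+\tau_-\Big(1-\frac{\veps}{2\zeta}\p_x\log\frac{\tau_+}{\tau_-}\Big)=\tau^2,\qquad
\tau_\pm=\tau\big(r_k\pm\veps(2k-1)!!\,\zeta^{-2k-1}\big).
\]
After division by $\tau^2$, each coefficient in $\veps$ and $r_0$ is a polynomial in $\zeta^{-1}$ for dimensional reasons. So we may put $\zeta=1$, and then $\tau_\pm=\tau(x,N\pm\veps)$. By the formulae above, the expression in brackets equals $-N/x$. Therefore
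\[
\big(2\sinh\tfrac{\veps\p_N}2\big)^2\log\tau=\log(-x/N).
\]
Since $(2\sinh\frac u2)^{-2}=u^{-2}-\sum_{g\ge1}\frac{(2g-1)B_{2g}}{(2g)!}u^{2g-2}$, we obtain
\[
c_gN^{2-2g}=\frac{(2g-1)B_{2g}}{(2g)!}\,\p_N^{2g-2}\log N=-\frac{B_{2g}}{2g(2g-2)}N^{2-2g}.\qedhere
\]
\end{proof}

\section{States and polarizations}

\subsection{States}

Let $V$ be a vector space with a non-degenerate symmetric form $(\,,)$. On $\cH=V((z))$ we put
\[
[f,f']=\big(f(z),f'(-z)\big),\qquad \omega(f,f')=\Res_{z=0}[f,f']\,dz .
\]
Operators preserving $[\,,]$ are called unitary. A \emph{polarization} is a Lagrangian complement $L$ of $\cH_+=V[[z]]$; the standard one is $\cH_-=z^{-1}V[z^{-1}]$. We identify $L$ with the continuous dual of $\cH_+$ by $\ell\mapsto\omega(\ell,\cdot)$. Any other polarization is a graph $L'=\{\ell+\Delta\ell\mid \ell\in L\}$, where $\Delta$ is a symmetric element of the completed tensor square of $\cH_+$. We call $\Delta$ the \emph{propagator} from $L$ to $L'$.

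\begin{defn}[cf.\ \cite{CI,G01}]
A \emph{state} assigns to each polarization $L$ symmetric $n$-linear forms $C^L_{g,n}$ on $\cH_+$, for $n\ge1$ and $2g-2+n>0$. Each of them vanishes when an argument is divisible by a high enough power of $z$. We require that $C^{L'}_{g,n}$ be the sum over stable graphs with vertices $C^L$ and edges $\Delta$.
\end{defn}

The graph sum acts on generating functions as $\exp(\frac{\veps^2}2\Delta)$, where $\Delta$ is viewed as a second order differential operator. So a state is determined by its value in one polarization, and this value can be prescribed freely. A cohomological field theory (CohFT) $\Omega$ defines a state by
\[
C^{\cH_-}_{g,n}(f_1,\dots,f_n)=\int_{\Mbar_{g,n}}\Omega_{g,n}\big(f_1(-\psi_1),\dots,f_n(-\psi_n)\big).
\]
If $\Omega$ has a unit $\one$, these are the Taylor coefficients of the ancestor potential at the \emph{base point} $z\one$. Givental's translations replace it by other base points in $z\cH_+$. Givental's action of a unitary power series $R$ is the transport of states by $R$, see \cite[Sect.\,2]{PPZ}.

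The trivial CohFT with base point $zw(z)$ will be called a \emph{KdV state}. Let $\cW_g(w)$ be the value of $\cW_g$ at $\sum_kr_k\psi^k=-\psi\,w(-\psi)$. By homogeneity,
\begin{equation}\label{dil}
C^{\cH_-}_{g,1}(zw)=(2-2g)\cW_g(w),\qquad g\ge2 .
\end{equation}
We will use the classification of semisimple theories in the following form.

\begin{thm}[\cite{G01,Tel}]\label{thm:GT}
Let $\Omega$ be a semisimple CohFT with unit. Then $V[[z]]$ has a basis $e_i$ with $[e_i,e_j]=\delta_{ij}$ such that, in the polarization spanned by the $z^{-k}e_i$ $(k\ge1)$, the state of $\Omega$ with base point $p$ is the direct sum of the KdV states with base points $[p,e_i]$. For the shifts of $\Omega$ by points $\sigma$ of its Frobenius manifold, one has $(z\,d+d\sigma\star)e_i=du_i\,e_i$, where the $u_i$ are canonical coordinates.
\end{thm}

\subsection{States of quintic type}

Put $\cH^Y=H^{\rm even}(Y)((z))$ and identify it with $P((z))$ by $h=H/z$. We give $H^jz^k$ the degree $j+k-1$, and let $\sF^k=z^{k+1}P[[z]]$ be the filtration by degree. For $a\in P$ we write $\hat a=za\in\sF^0$. Then
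\begin{equation}\label{pairing}
[a,b]=z^{-3}\pair ba,\qquad \omega(\hat a,\hat b)=\pair ab .
\end{equation}

The fundamental solution $S^Y_t$ of the quantum differential equation of $Y$ is unitary. It preserves the degree and the standard polarization $\cH^Y_-$, and it maps $x^0\one$ to the point $X\in\Lambda$ with coordinates $(x^0,x^0t)$. We use it to transport the ancestor state of $Y$ at $t$ with base point $x^0z\one$, and call the result the \emph{graded state at $X$}. It is defined on a graded subspace whose components of degree $-1,0,1$ are $\C X$, $T$, $X^\perp$ and which contains $\sF^2$.

By the dimension constraint, its correlators vanish unless the total degree is zero. By the divisor and dilaton equations, its correlators on $T$ are the derivatives of the functions \eqref{calF}, except that $\frac\chi{24}-1$ is replaced by $\frac\chi{24}$.

\begin{defn}
Let $\cH^Y_+\subset\cH^Y$ be a Lagrangian submodule over power series in $z$, whose associated graded is the above subspace. A state on $\cH^Y_+$ is \emph{of quintic type at $X$} if, in the polarization $\cH_-^Y$, a correlator of vectors $f_i\in\sF^{k_i}$ vanishes when $\sum k_i>0$, and equals the graded correlator of their leading terms when $\sum k_i=0$.
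\end{defn}

We will repeatedly use the following observation. In a graph sum with vertices of quintic type, suppose that every edge and every leg has non-negative degree. If one of them has positive degree, then some vertex has positive degree and the term vanishes. Otherwise only the leading terms contribute.

\begin{lem}\label{lem:quintic}
Consider a state of quintic type at $X$, and a polarization $L$ containing $\hat a_0$, $\hat a_1$ and $z\hat a_0$. Then the propagator $\Delta$ from $\cH_-^Y$ to $L$ has non-negative degree, and
\[
C^L_{g,1}(f)=d\cF_g^\con(\gr f)\qquad\text{for } g\ge2,\ f\in\sF^0\cap\cH_+^Y .
\]
\end{lem}

\begin{proof}
The functionals defined by the three vectors span the annihilator of $\sF^1\cap\cH_+^Y$. The one defined by $z\hat a_0$ spans the annihilator of $\sF^0\cap\cH^Y_+$. Their images under $\Delta$ are the $\cH_+^Y$-components of the three vectors, which lie in $\sF^0$, $\sF^0$ and $\sF^1$. Hence $\Delta$ has non-negative degree, and by the observation we may pass to the graded state.

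We undo $S_t^Y$. The degree zero part of $\Delta$ is then $\Delta_A+\one\otimes u+u\otimes\one$ with $u$ of degree one. After rescaling $a_0$ we can write
\[
\hat a_0=-\tfrac15H^3z^{-2}+\tfrac\beta5H^2z^{-1}+a_+,\qquad a_+\in\operatorname{span}(z\one,H).
\]
On the vectors $x^0z\one+\tilde xH$ this defines the functional $\ell=x^0+\beta\tilde x$, and $\Delta_A\ell=a_+$. The condition $z\hat a_0\in L$ gives $u=-\frac\beta5H^2-za_+$.

Let $\mathcal A$ be the exponentiated ancestor potential, restricted to the points $\mathbf q=x^0z\one+\tilde xH+s\one+\sigma u$. The string equation $\p_{[\mathbf q/z]_+}\mathcal A=\frac1{2\veps^2}(\mathbf q(0),\mathbf q(0))\mathcal A$ becomes
\[
x^0\p_s\mathcal A=-\frac\sigma{\veps^2}\,\mathcal D\mathcal A,\qquad \mathcal D=\beta\tilde x-\veps^2\p_{a_+}.
\]
For degree reasons $\mathcal Z=\mathcal A|_{s=0}$ does not depend on $\sigma$. Thus $\mathcal A=\exp\big(-\frac{s\sigma}{\veps^2}\frac1{x^0}\mathcal D\big)\mathcal Z$, and
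\[
e^{\veps^2\p_s\p_\sigma}\mathcal A\big|_{s=\sigma=0}=\sum_{k\ge0}\Big(-\frac1{x^0}\mathcal D\Big)^k\mathcal Z=(\ell-\veps^2\p_{a_+})^{-1}(x^0\mathcal Z).
\]
Since $e^{\veps^2\Delta_A/2}\circ(\ell-\veps^2\p_{a_+})=\ell\circ e^{\veps^2\Delta_A/2}$, the generating function of $C^L$ on $T$ is
\[
\ell^{-1}e^{\veps^2\Delta_A/2}(x^0\mathcal Z).
\]
The factor $x^0$ changes $\frac\chi{24}$ into $\frac\chi{24}-1$, so $x^0\mathcal Z$ generates the vertices of Definition \ref{def:con}. The factor $\ell^{-1}$ affects only genus one. The claim now follows from Lemma \ref{lem:leg}.
\end{proof}

\section{A Fano fivefold}

\subsection{The quantum differential equation}

Let $\varphi(\xi_0,\dots,\xi_4)=0$ be the equation of $Y$, and let $Z$ be the blow-up of $\bbP^5$ along $Y=\{\xi_5=\varphi=0\}$. It is the hypersurface $\zeta_0\xi_5=\zeta_1\varphi$ in a toric $\bbP^1$-bundle over $\bbP^5$. Let $\C^*$ act by scaling $\xi_5$ and $\zeta_1$. The equivariant classes of the coordinate divisors are
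\[
\xi_0,\dots,\xi_4:\ H,\qquad \xi_5:\ H+\lambda,\qquad \zeta_0:\ G,\qquad\zeta_1:\ G-4H+\lambda .
\]
The classes $H,G$ generate the nef cone, and $c_1(Z)=H+G$ is ample. We denote the dual Novikov variables by $q_1,q_2$.

The fixed locus $\Sigma$ consists of $Y$, the divisor $\{\zeta_1=0\}\cong\bbP^4$, and a point. On $Y$ we have $G=4H-\lambda$, and the normal bundle has Chern roots $H+\lambda$ and $4H-\lambda$. We specialize the equivariant parameter to $\lambda=\sqrt{-1}$, so that the Euler class of this bundle has constant term $1$.

From now on $V$ is the even equivariant cohomology of $Z$. It has dimension $10$ and is generated by $H$ and $G$. The \emph{state of $Z$} is its ancestor state restricted to even classes. Since $Z$ is Fano, the dimension constraint shows that
\begin{equation}\label{poly}
\text{the correlators } C^{\cH_-}_{g,n}\text{ of $Z$ have coefficients in }\C[q_1,q_2].
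\end{equation}

Let $S^Za=a+\sum_\alpha\langle a,\frac{\phi_\alpha}{z-\psi}\rangle\phi^\alpha$ be the unitary fundamental solution built from the genus zero two-point invariants, and put $S=q_1^{H/z}q_2^{G/z}e^{q_2/z}S^Z$. It intertwines $zq_1\p_{q_1}$ and $zq_2\p_{q_2}$ with
\[
\nabla=zq_1\p_{q_1}+H\star,\qquad \nabla_2=zq_2\p_{q_2}+G\star+\,q_2 .
\]
The equivariant mirror theorem for toric complete intersections \cite{G98}, together with \cite{KKP}, gives
\begin{equation}\label{I}
S\one=q_1^{H/z}q_2^{G/z}\sum_{d_1,d_2\ge0}\frac{q_1^{d_1}q_2^{d_2}\,(H+G+\lambda)_{d_1+d_2}}{(H)_{d_1}^5(H+\lambda)_{d_1}(G)_{d_2}(G-4H+\lambda)_{d_2-4d_1}},
\end{equation}
where $(x)_d=\prod_{m\le d}(x+mz)/\prod_{m\le0}(x+mz)$. Here the factor $e^{q_2/z}$ accounts for the mirror map, since the sum is $1+q_2/z+O(z^{-2})$.

We always expand the coefficients of $S^Z$ in Laurent series at $z=0$. Let $\gamma(x)$ be the Stirling series
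\[
\log\gamma(x)=\frac{x\log x-x}z+\frac12\log x+\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}\Big(\frac zx\Big)^{2k-1},
\]
so that $\gamma(x+z)=(x+z)\gamma(x)$. Put
\[
\Gamma(x)=\frac{\gamma(\lambda+x)\,\gamma(-\lambda+4x)}{\gamma(\lambda)\,\gamma(-\lambda)},\qquad
\pi_Yf=q_2^{\lambda/z}\,\Gamma(H)^{-1}(Sf)\big|_Y .
\]
The product of $\Gamma(H)$ and its image under $z\mapsto-z$ is the Euler class of the normal bundle of $Y$. So $\Gamma(H)^{-1}$ carries the twisted pairing of $Y$ to the pairing of $\cH^Y$.

\begin{lem}\label{lem:piY}
Let $y=q_1q_2^4/(\lambda+q_2)^5$ and $c=\lambda/(\lambda+q_2)$. Then
\[
\pi_Y\one=c\Big(1+\sum_{j\ge1}z^jK_j(D)\Big)\Pi(y),
\]
where the $K_j$ are polynomials whose coefficients are rational in $q_2$, with poles only at $q_2=-\lambda$. For any $f\in V$, each coefficient of $\pi_Yf$ is a finite linear combination of the $D^k\Pi$, with coefficients in $\C[q_1,q_2,(\lambda+q_2)^{-1}]$.
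\end{lem}

\begin{proof}
On $Y$ only the terms of \eqref{I} with $d_1=d$, $d_2=4d+k$, $k\ge0$ survive. Writing $n=d+h$, we find that $\pi_Y\one$ is obtained from the series $\Pi(q_1q_2^4)$ by multiplying its $d$-th term by
\[
\Gamma(zn)^{-1}\sum_{k\ge0}\binom{5n+k}k\frac{q_2^k}{\prod_{m=1}^k\big(z(4n+m)-\lambda\big)} .
\]
We have $\Gamma(zn)=\lambda^{5n}(1+O(z))$, where the coefficients of the second factor are polynomials in $n$. At $z=0$ the sum over $k$ equals $(1+q_2/\lambda)^{-5n-1}$. Its higher coefficients in $z$ are obtained from this function by applying polynomials in $n$ and $q_2\p_{q_2}$. This proves the first claim.

The vector $\nabla^i\nabla_2^j\one$ equals $H^iG^j$ plus classes of lower degree with coefficients in $\C[q_1,q_2,z]$. By induction on the degree, every $f\in V$ is obtained from $\one$ by a polynomial in $q_1,q_2,z,\nabla,\nabla_2$. The map $\pi_Y$ intertwines $\nabla$ with $zD$ and $\nabla_2$ with $zq_2\p_{q_2}-\lambda$, so the second claim follows.
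\end{proof}

\begin{lem}\label{lem:spec}
The operator $H\star$ on $V$ has the eigenvalue $0$ with multiplicity four and six further eigenvalues $\theta_1,\dots,\theta_6$. Fix a small $q_2\neq0$. Then the $\theta_i$ are regular and pairwise distinct at $\delta=0$. Exactly one of them, say $\theta_1$, vanishes there, and $\theta_1=\kappa\delta+O(\delta^2)$ with $\kappa\ne0$.
\end{lem}

\begin{proof}
Put $b=G-4H+\lambda$. The differential equations satisfied by \eqref{I} show that the joint eigenvalues $(H,G)$ of $\nabla,\nabla_2$ modulo $z$ satisfy
\[
b(b+4H-\lambda)=q_2(b+5H),\qquad H^5(H+\lambda)=q_1(b+5H)\,b^4 .
\]
Near $q=0$, four eigenvalues belong to $Y$ and lie near $(H,b)=(0,0)$, five belong to $\bbP^4$ and lie near $(0,\lambda)$, and one belongs to the point and lies near $(-\lambda,0)$. For $H\neq0$ put $m=b/H$. Apart from the solution $m=-5$, which is near none of these points, the equations become
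\begin{equation}\label{roots}
\lambda m+q_2=q_1m^5(m+4),\qquad H=\frac{(\lambda+q_2)m+5q_2}{m(m+4)}=q_1(m+5)m^4-\lambda .
\end{equation}
For small $q_2$ the only solution near $(0,0)$ is $(0,0)$ itself. On the $\bbP^4$ block at $q_2=0$, the classes $1,H,\dots,H^4$ are independent and $H^5=q_1(\lambda-4H)^4$. So its five eigenvalues are distinct. Thus the $\theta_i$ are the values of $H$ at the six roots $m$ of \eqref{roots}.

At $\delta=0$ we have $q_1=(\lambda+q_2)^5/(5^5q_2^4)$. As $q_2\to0$, one root tends to $-4$, and there $H\to\infty$. The other five are $m=q_2\mu/\lambda$, where $\mu$ tends to the roots of $\mu+1=4\mu^5/5^5$. These roots are simple, and the limits $\lambda(\mu+5)/(4\mu)$ of $H$ are distinct. Finally, $m=-5q_2/(\lambda+q_2)$ is an exact root at $\delta=0$, and it is a simple zero of $H$. The variable $m$ is a local coordinate on the $q_1$-line there, so $\kappa\ne0$.
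\end{proof}

\subsection{Localization}

Let $\Omega^\Sigma_\sigma$ be the CohFT of $\Sigma$, twisted by the inverse Euler class of the normal bundle and shifted by $\sigma\in H^*(\Sigma)$. Let $S^\Sigma_\sigma$ be its fundamental solution. We identify the cohomology of $Z$ with that of $\Sigma$ by restriction, and in this subsection we keep the odd classes.

\begin{prop}\label{prop:loc}
Over $\C[[q_1,q_2]]$ there is a class $\sigma$, vanishing at $q=0$, such that $R=(S^Z)^{-1}S^\Sigma_\sigma$ is a unitary power series in $z$. It carries the state of $\Omega^\Sigma_\sigma$ with base point $zR^{-1}\one$ to the ancestor state of $Z$.
\end{prop}

\begin{proof}
This is Givental's argument \cite{G01}, in the form given for toric bundles in \cite{CGT}. We repeat it because the one-dimensional orbits of $Z$ can break.

Apply virtual localization \cite{GP}. A component of the source of a fixed stable map either maps into $\Sigma$ or covers an orbit closure. In the second case it is rational and has at most two special points. Call a maximal connected subcurve mapped into $\Sigma$ a \emph{core} if it is not contracted in $\Mbar_{g,n}$. The rest of the curve consists of genus zero trees. Each tree is contracted to an unmarked smooth point, to a marked point, or to a node.

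A tree meets a core along a cover of an orbit, so the torus acts nontrivially on the smoothing of the connecting node. Such nodes persist on each component of the fixed locus, and the localization contribution factors across them. A node between two covers may be smoothable, but it lies inside a tree. Summing over the three kinds of trees gives power series $\epsilon(z)$, $\mathsf L(z)$, $\mathsf E(z,z')$ that do not depend on $g,n$; we include the empty tree in $\mathsf L$. Thus the CohFT of $Z$ is a sum over stable graphs of twisted descendant classes of $\Sigma$, with $\mathsf L$ on the legs, $\mathsf E$ on the edges, and any number of insertions of $\epsilon$.

Apply the same decomposition in genus zero to the marking that carries $1/(z-\psi)$, according to whether or not it lies on a subcurve mapped into $\Sigma$. This shows that $zS^Z\one$ is the point of the twisted Lagrangian cone of $\Sigma$ with regular part $z\one+\epsilon$, and that $S^Za$ is the tangent vector there with regular part $\mathsf La$. The tangent space has the form $S^\Sigma_\sigma\cH_+$ for a unique $\sigma$ \cite{CG}. Hence $R^{-1}=(S_\sigma^\Sigma)^{-1}S^Z=[(S_\sigma^\Sigma)^{-1}\mathsf L]_+$ is a unitary power series.

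Now use the comparison of descendants and ancestors \cite[Appendix 2]{CG} at every vertex. It replaces an insertion $f$ by $[(S^\Sigma_\sigma)^{-1}f]_+$. It replaces the insertions of $\epsilon$ by the shift $\sigma$ and the translation to the base point $zR^{-1}\one$. We obtain a graph sum with the vertices and legs of Givental's action of $R$.

It remains to compare the edges. Both graph sums are CohFTs. Suppose that their edge terms differ, and let $\Delta'$ be the coefficient of a monomial in $q$ of lowest degree in the difference. At this order, the difference of the two genus zero theories is the sum over boundary divisors of $\Delta'$ contracted with the classical theory. Restrict it to one divisor. The gluing axiom accounts for all terms except the self-intersection term, so $(\psi+\psi')\Delta'$ contracted with the classical theory vanishes. With many markings on both sides of the node this forces $\Delta'=0$.
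\end{proof}

\subsection{Splitting near the conifold point}

We fix a small $q_2\ne0$ and use $y$ in place of $q_1$. We embed $\cH^Y$ in $\cH$ by the adjoint of $\pi_Y$, that is, by the rule $[f,f']=[\pi_Yf,f']$ for $f\in\cH$, $f'\in\cH^Y$.

\begin{prop}\label{prop:split}
Over $\cM$ there are $e_1,\dots,e_6\in\cH_+$ with $[e_i,e_j]=\delta_{ij}$ and $\nabla e_i=\theta_ie_i$, and orthogonal decompositions
\[
\cH=\cH^Y\oplus\bigoplus_i\cM((z))e_i,\qquad \cH_+=\cH^Y_+\oplus\bigoplus_i\cM[[z]]e_i,
\]
in which $\pi_Y$ is the projection to the first summand. In the polarization $L_0$ spanned by $\cH_-^Y$ and the $z^{-k}e_i$ $(k\ge1)$, the state of $Z$ is the direct sum of a state of quintic type at $X=c\,\Pi(y)$ and of the KdV states with base points $zw_i$, where $w_i=[\one,e_i]$.
\end{prop}

\begin{proof}
We first argue with formal series in $q$. By Proposition \ref{prop:loc}, the state of $Z$ is a direct sum over the components of $\Sigma$.

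Consider the component $Y$. In degree $d$ its twisting class is $\lambda^{-5d}$ plus classes of positive degree. The $H^0$-component $\sigma_0$ of $\sigma$ does not affect the ancestor classes, the $H^2$-component changes $t$, and the other components have positive degree. The base point lies in $\sF^0$, with leading term proportional to $z\one$. By the dimension constraint, the twisted ancestor correlators therefore vanish in positive total degree and agree with the untwisted ones in total degree zero.

For the same reasons, the restriction of $\pi_YR$ to this component is $e^{(\sigma_0+q_2)/z}$ times a filtered unitary isomorphism with associated graded $S_t^Y$. By Lemma \ref{lem:piY}, $\pi_Y\one$ has a pole of finite order in $z$. Hence $\sigma_0+q_2=0$, and the leading term of the base point is $c\,\Pi(y)$. The image of the standard polarization differs from $\cH_-^Y$ by a propagator of positive degree. The odd classes of $Z$ belong to $Y$ and have positive degree, so the odd edges do not contribute in total degree zero either. We obtain a state of quintic type on $\cH_+^Y=\pi_Y\cH_+$.

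Next consider the other two components. Curves of $G$-degree zero lie in $\bbP^4$, so on $\bbP^4$ both the shift and the translation vanish at $q_2=0$. By the proof of Lemma \ref{lem:spec}, the theories of $\bbP^4$ and of the point are semisimple over $\C((q_1^{1/5}))[[q_2]]$. Theorem \ref{thm:GT} provides the vectors $e_i$. Since $R$ intertwines the quantum connections, they diagonalize $\nabla$ and $\nabla_2$.

We now pass to analytic functions. The embedding of $\cH^Y$ converges by Lemma \ref{lem:piY}. The coefficients of $e_i$ are determined one after another by inverting $H\star-\,\theta_i$ on the complement of its kernel and integrating a closed one-form. By \eqref{roots}, each of $\theta_i$ and $\theta_i-\theta_j$ is a unit or $q_1^{1/5}$ times a unit in the ring of convergent series in $q_1^{1/5},q_2$. So these coefficients converge for small $q$ with $q_1\ne0$.

For fixed $q_2$, all these objects continue along any path avoiding the finitely many points where eigenvalues collide. The propagator from $\cH_-$ to $L_0$ is obtained from them by finite linear algebra at each order, and is therefore meromorphic along the path. By \eqref{poly}, so are the correlators $C^{L_0}_{g,n}$, and in particular the derivatives of the $\cF_g$. The assertions of the proposition are identities between these functions, so they persist over $\cM$.
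\end{proof}

\section{Proof of the conifold gap}

\subsection{Regular vectors}

In general neither the embedding of $\cH^Y$ nor $e_1$ is regular. We single out the vectors that are. Note that $\nabla$ acts on $\cH^Y$ as $zD$. Define
\[
v_0=z^2\hat a_0,\qquad v_1=z(\hat a_1-t_c\hat a_0).
\]

\begin{lem}\label{lem:v}
For $a\in a_1^\perp$ the vector $\hat a\in\cH$ is regular. The vectors $v_0,v_1$ are regular, lie in $\sF^1\cap\cH_+^Y$, and are linearly independent at $z=\delta=0$. Moreover
\[
[v_i,v_j]=0,\qquad \nabla v_0=0,\qquad \nabla v_1=-(Dt_c)\,v_0,\qquad [\one,v_0]=-X^0+O(z).
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:piY} and \eqref{pairing}, for $f\in V$ the coefficients of $[f,\hat a]$ are combinations of derivatives of $\pair a\Pi$ with regular coefficients. These are regular by \eqref{coni}, and the pairing on $V$ is constant. So $\hat a$ is regular.

A vector of $\sF^1$ lies in $\cH_+^Y$ if and only if its leading term is orthogonal to $X$. This holds for $v_0$ and $v_1$. The displayed identities follow from \eqref{pairing}, from $\pair{a_0}{a_1}=0$, and from Lemma \ref{lem:piY}. In the same way
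\[
[\nabla\one,v_0]=O(z),\qquad [\nabla\one,v_1]=X^0Dt_c+O(z).
\]
Since $X^0$ and $Dt_c$ do not vanish at $\delta=0$, the two vectors are independent there.
\end{proof}

Let $\cI$ be the $\cO[[z]]$-span of $v_0,v_1$, and let $\cI_\cM$ be their $\cM[[z]]$-span.

\begin{lem}\label{lem:e}
There are regular vectors $\tilde e_i\in e_i+\cI_\cM$ for $i=1,\dots,6$. The vectors $v_0,v_1,\tilde e_1,\dots,\tilde e_6$ are part of a basis of $V\otimes\cO[[z]]$. For $i\ne1$ the vector $e_i$ is itself regular, and $w_i(0)$ does not vanish at $\delta=0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:v}, $\cI$ is an isotropic direct summand of $V\otimes\cO[[z]]$ preserved by $\nabla$. Hence $\cI^\perp/\cI$ is a free $\cO[[z]]$-module of rank six, with a perfect pairing and an action of $\nabla$. The module $\cH_+^Y$ has rank four, so $\cI_\cM$ is its own orthogonal complement in $\cH_+^Y$. Therefore $\cI^\perp/\cI$ becomes $\bigoplus_i\cM[[z]]e_i$ over $\cM$.

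Modulo $z$, the operator $\nabla$ on $\cI^\perp/\cI$ has the eigenvalues $\theta_i$, which are distinct at $\delta=0$ by Lemma \ref{lem:spec}. So $\nabla$ can be diagonalized over $\cO[[z]]$. After rescaling we get a basis on which it acts by the $\theta_i$. Over $\cM$ such eigenvectors are unique up to factors in $\C[[z]]$. Hence the classes of the $e_i$ belong to $\cI^\perp/\cI$, and being orthonormal they form a basis. Take for $\tilde e_i$ any lifts to $\cI^\perp$.

For $i\neq1$, $\theta_i$ is a simple eigenvalue of $H\star$ on all of $V$ at $\delta=0$, so the same argument shows that $e_i$ is regular. Then $e_i(0)\star e_i(0)$ is a multiple of $e_i(0)$, and its pairing with $\one$ equals $1$. Thus $w_i(0)\ne0$.
\end{proof}

\subsection{A regular polarization without interaction}

\begin{prop}\label{prop:key}
Let $g\geq2$, and let $f\in\cH_+$ be a regular vector with $\pi_Yf\in\sF^0$. Then
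\begin{equation}\label{key}
d\cF_g^\con(\gr\pi_Yf)+\sum_{i=1}^6C^{(i)}_{g,1}\big([f,e_i]\big)\in\cO,
\end{equation}
where $C^{(i)}$ denotes the standard correlators of the KdV state with base point $zw_i$.
\end{prop}

\begin{proof}
Let $\mathcal N$ be the $\cO$-span of the vectors $z^{-k}v_0$, $z^{-k}v_1$, $z^{-k}\tilde e_i$ with $k\ge1$. It is isotropic for $\omega$, because the $[\,,]$-products of $v_0,v_1,\tilde e_i$ are constants. By Lemma \ref{lem:e}, it projects isomorphically onto a direct summand $N$ of $\cH_-\otimes\cO$.

Choose a complement $N'$ of $N$. The module $\mathcal N$ is the graph of a map from $N$ to $\cH_+$. This map defines a bilinear form on $N\times(N\oplus N')$, which is symmetric on $N\times N$. Extend it symmetrically, by zero on $N'\times N'$. We obtain a regular propagator from $\cH_-$ to a polarization $L\supset\mathcal N$. By \eqref{poly}, $C^L_{g,1}(f)\in\cO$.

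We compute the same correlator over $\cM$, using the propagator $\Delta$ from $L_0$ to $L$. By Lemma \ref{lem:e}, the vector $z^{-k}\tilde e_i$ is congruent to an element of $z^{-k}e_i+\cI_\cM$ modulo the vectors $z^{-j}v_0,z^{-j}v_1\in L$ with $j\ge1$. Therefore
\[
\Delta(z^{-k}e_i)\in\cI_\cM\subset\sF^1\cap\cH_+^Y .
\]
This has two consequences. No edge joins two KdV vertices, or a KdV vertex to itself. And an edge joining a KdV vertex to a quintic vertex has positive degree at the quintic end.

Next, $L$ contains
\[
z\hat a_0=z^{-1}v_0,\qquad \hat a_0=z^{-2}v_0,\qquad \hat a_1=z^{-1}v_1+t_cz^{-2}v_0 .
\]
So the component of $\Delta$ in $\cH_+^Y\otimes\cH_+^Y$ satisfies the hypothesis of Lemma \ref{lem:quintic}, and in particular has non-negative degree.

In a graph with vertices of both kinds, the quintic vertices thus have positive total degree, and the graph contributes zero. The graphs with only quintic vertices give the first term of \eqref{key}, by Lemma \ref{lem:quintic}. The remaining graphs consist of a single KdV vertex and give the second term.
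\end{proof}

\subsection{The gap}

\begin{prop}\label{prop:gap}
For $g\ge2$ there is a constant $\gamma_g$ such that $\cF_g^\con-\gamma_g(X^1)^{2-2g}$ is regular.
\end{prop}

\begin{proof}
The tangent vector $\p/\p X^0$ to $\Lambda$ at fixed $X^1$ is
\[
b=\frac{X\,DX^1-X^1DX}{(X^0)^2Dt_c}\in T\cap a_1^\perp .
\]
The logarithms in \eqref{coni} cancel in the numerator, so $b$ is regular. By Lemma \ref{lem:v}, $\hat b\in\cH$ is regular. Since $\omega(z\hat a_0,\one)=-X^0$ is invertible in $\cO$, the vector
\[
f=\hat b-\frac{\omega(\hat b,\one)}{\omega(z\hat a_0,\one)}\,z\hat a_0\in\sF^0
\]
is regular as well.

We claim that $f\in\cH^Y_+$. Its leading term is $b\in T$, so it differs from an element of $\cH_+^Y$ by some $f'\in\sF^1$. Both $f$ and $\cH_+^Y$ are $\omega$-orthogonal to $\one$, hence so is $f'$. Then the leading term of $f'$ is orthogonal to $X$, and $f'\in\cH_+^Y$.

We have $[f,e_i]=0$ for all $i$. So Proposition \ref{prop:key} says that $\p\cF_g^\con/\p X^0$ is regular. Write $\cF_g^\con=(X^0)^{2-2g}f_g(t_c)$. Then $(2g-2)f_g+t_cf_g'$ is regular, that is,
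\[
(t_c^{2g-2}f_g)'\in t_c^{2g-3}\cO .
\]
Integration gives $f_g\in\gamma_gt_c^{2-2g}+\cO$.
\end{proof}

\subsection{The leading coefficient}

We say that a series $\sum_kz^kf_k(\delta)$ has \emph{weight at least $n$} if each $f_k$ is meromorphic at $\delta=0$ and $f_k=O(\delta^{n-2k})$. Regular series have weight at least $0$.

\begin{lem}\label{lem:w}
Up to terms of weight at least $-1$,
\[
w_1(z)=\frac{w_*}{\delta^2}\sum_{k\ge0}(2k+1)!!\Big(-\frac z{\kappa\delta^2}\Big)^k,
\]
where $w_*$ is a constant with $\kappa^3w_*^2=-5c^2$.
\end{lem}

\begin{proof}
Write $e_1=\tilde e_1+\alpha v_0+\beta v_1$ with $\alpha,\beta\in\cM[[z]]$. We have $(\nabla-\theta_1)\tilde e_1=\rho_0v_0+\rho_1v_1$ with $\rho_0,\rho_1\in\cO[[z]]$. Let a bar denote the substitution $z\mapsto-z$. By Lemma \ref{lem:v}, the equation $\nabla e_1=\theta_1e_1$ is equivalent to
\[
(zD+\theta_1)\bar\beta=\bar\rho_1,\qquad (zD+\theta_1)\bar\alpha=\bar\rho_0-\bar\beta\,Dt_c .
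\]
The operator $zD+\theta_1$ is invertible on $\cM[[z]]$. It equals $\kappa\delta-z\p_\delta$ plus an operator that raises the weight by at least two. So $\bar\beta$ has weight at least $-1$, and its leading part is a constant multiple of
\[
\phi=(\kappa\delta-z\p_\delta)^{-1}1=\frac1{\kappa\delta}\sum_{k\ge0}(2k-1)!!\Big(-\frac z{\kappa\delta^2}\Big)^k .
\]
Similarly, $\bar\alpha$ has weight at least $-2$, and its leading part is a constant multiple of $(\kappa\delta-z\p_\delta)^{-1}\phi=-\kappa^{-1}\p_\delta\phi$. Now
\[
w_1=[\one,\tilde e_1]+\bar\alpha\,[\one,v_0]+\bar\beta\,[\one,v_1],
\]
and the three brackets are regular. This gives the stated form of $w_1$.

To find $w_*$, evaluate $[\nabla^3\one,\one]$ at $z=0$ in the decomposition of Proposition \ref{prop:split}. By \eqref{yukawa}, \eqref{pairing} and Lemma \ref{lem:piY},
\[
(H\star H\star H,\one)=\frac{5c^2}\delta+\sum_{i=1}^6\theta_i^3\,w_i(0)^2 .
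\]
The left side is polynomial in $q$, and the terms with $i\ne1$ are regular. The poles at $\delta=0$ must cancel, so $\kappa^3w_*^2=-5c^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{prop:key} to $f=z\one$. The leading term of $\pi_Yf$ is $X$, and $[f,e_i]=zw_i$. By the homogeneity of $\cF_g^\con$ and \eqref{dil},
\[
\cF_g^\con+\sum_{i=1}^6\cW_g(w_i)\in\cO .
\]
The terms with $i\ne1$ are regular by Lemma \ref{lem:e}. By Lemma \ref{lem:w}, the KdV variables of the remaining term are
\[
r_k=\alpha\beta^{k-1}(2k-1)!!\,\big(1+O(\delta)\big),\qquad \alpha=-\frac{w_*}{\delta^2},\quad\beta=\frac1{\kappa\delta^2}.
\]
Here $\alpha^2\beta^{-3}=-5c^2\delta^2=-(X^1)^2(1+O(\delta))$ by \eqref{coni}. Proposition \ref{prop:kdv} gives
\[
\cW_g(w_1)=(-1)^g\frac{B_{2g}}{2g(2g-2)}(X^1)^{2-2g}\big(1+O(\delta)\big).
\]
Comparing with Proposition \ref{prop:gap}, we find $\gamma_g=(-1)^{g-1}B_{2g}/(2g(2g-2))$.
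\end{proof}

\section{Example: genus two}

The genus two free energy of the KdV hierarchy is \cite{DZ}
\[
\cW_2=\frac{v^{(4)}}{1152\,v_x^2}-\frac{7v^{(3)}v_{xx}}{1920\,v_x^3}+\frac{v_{xx}^3}{360\,v_x^4}.
\]
On the solution $v=\frac12-\frac{N^2}{2x^2}$ of the Legendre flow of Section \ref{sec:kdv} it equals
\[
\frac1{N^2}\Big(-\frac{60}{1152}+\frac{252}{1920}-\frac{27}{360}\Big)=\frac1{240N^2},
\]
in agreement with Proposition \ref{prop:kdv}. At the conifold point we have $N^2=-(X^1)^2$ to leading order. So the singular KdV theory contributes $-1/(240(X^1)^2)$, and Theorem \ref{main} reads
\[
\cF_2^\con=\frac1{240\,(X^1)^2}+O(1).
\]
For $X=\Pi(y)$ the leading singularity is $\frac1{1200}(1-5^5y)^{-2}$.

\section{Conclusion}

We have shown that, in the conifold frame, the free energy of the quintic is minus the free energy of one KdV theory up to a regular function, and we have deduced the conifold gap in all genera. This supplies the last boundary condition in the algorithm of \cite{HKQ}. Liu and Ruan \cite{LR} showed that, provided the gap holds, their Castelnuovo bound completes the determination of all Gromov--Witten invariants of the quintic up to genus $53$. By Theorem \ref{main} this proviso is satisfied. In higher genus these conditions no longer fix all the constants, and further boundary conditions remain to be found.

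The proof used three properties of $Z$. Its invariants are polynomial, its remaining fixed components have semisimple theories, and a single simple eigenvalue meets the Calabi--Yau summand at the conifold point. We have verified these only for the quintic. We expect that similar blow-ups will give the gap for anticanonical hypersurfaces in other toric fourfolds.

\end{document}
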